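\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\sm}{\setminus}
\newcommand{\sse}{\subseteq}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Ev}{\mathcal{E}}

\title{Truthful Auction Design with Submodular Bidders:\\
A Golden-Ratio Barrier That Randomization Overcomes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a combinatorial auction with submodular bidders, an algorithm with
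polynomial communication can recover about a $1-1/e \approx 0.632$
fraction of the optimal welfare. It has been open whether deterministic
truthful mechanisms can match the best algorithms, and whether they can
match the best randomized truthful mechanisms.

This paper answers both questions in the negative. For every number
$n \ge 2$ of submodular bidders, a deterministic truthful mechanism that
beats $1/\varphi = (\sqrt5-1)/2 \approx 0.618$ by a constant needs
$2^{m/\mathrm{polylog}(m)}$ bits of communication, where $m$ is the number
of items. For two bidders, we give a universally truthful mechanism with
polynomial communication and ratio $2/3$, improving on the previous best
ratio of $1/\varphi$. The lower bound resembles an argument of Bahrani,
Garimidi, and Roughgarden about blockchain fees, in which one party's
valuation is boosted in a way that the other party's prices cannot see.
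\end{abstract}

\section{Introduction}

\subsection{Truthful Mechanisms for Combinatorial Auctions}

A combinatorial auction divides $m$ items among $n$ bidders, each with a
private value for every bundle, so as to maximize the total value. The
designer faces two obstacles. A valuation is too large to write down, so
the bidders can communicate only a small part of it. The bidders are also
strategic, so the auction should be \emph{truthful}, meaning that no bidder
gains by acting as if it had a different valuation.

For submodular valuations, either obstacle can be handled alone. The VCG
mechanism is truthful and optimal, but needs exponential
communication~\cite{NS06}. Without incentives, polynomially many value
queries give a $(1-1/e-\eps)$-approximation~\cite{V08}, even
deterministically~\cite{BF24}.

Much less is known about handling both at once. The lower bounds in the
literature for truthful mechanisms with submodular bidders either restrict
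the mechanism, restrict its queries or computation, or apply equally to
algorithms. Ron, Thomas, Weinberg, and Zhang~\cite{RTWZ24} point out that
it is unknown whether truthfulness costs anything at all for this class in
the communication model. A related question is whether randomization
helps. The best known randomized mechanisms are better than the best known
deterministic ones, even for two bidders~\cite{Q26}, but no lower bound has
shown that they must be.

\subsection{Blind Prices and Boosted Valuations}\label{ss:idea}

Our approach has a parallel in a different area. Bahrani, Garimidi, and
Roughgarden~\cite{BGR23} study transaction fee mechanisms in which a block
producer has a private valuation for blocks. They show that if such a
mechanism is incentive-compatible for both the producer and the users, then
it charges no fees. Their proof rests on two observations. First, a user's
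price cannot depend on the producer's valuation. Second, that valuation can
be boosted so that the producer's choice stays the same while the user's
options change drastically. The same prices must then work before and after
the boost.

We also boost a valuation, in a two-bidder auction, with Alice in the role of the
producer and Bob in the role of the user. There are two differences.

First, Bob's prices may depend on Alice's valuation. But a mechanism with
low communication can offer him only a limited number of price
lists~\cite{D16}. His prices are therefore blind to most of the fine
details of her valuation.

Second, our boost is calibrated. We raise Alice's value for each of many
items that Bob wants, exactly until she is indifferent about taking it. Her
original bundle remains optimal, but fine details of her valuation now
decide which bundle she takes. Bob's prices cannot track these details, so
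his bundle must avoid all of her tied bundles, although she receives only
one of them.

\subsection{Overview of Results}

Write $\varphi = (1+\sqrt5)/2$. Our first result (Theorem~\ref{t:lower})
is that, for every $n \ge 2$ and $\eps>0$, a deterministic truthful
$(1/\varphi+\eps)$-approximation for submodular bidders needs
$2^{m/\mathrm{polylog}(m)}$ bits of communication. The mechanism may leave
items unallocated, and need not be VCG-based or invariant to scaling.
Because $1/\varphi < 1-1/e$, deterministic truthful mechanisms are strictly
weaker than deterministic algorithms for every number $n\ge2$ of submodular
bidders.

Our second result (Theorem~\ref{t:upper}) is a universally truthful
$2/3$-approximation for two submodular bidders with polynomial
communication. Because $1/\varphi < 2/3$, randomization strictly helps. We
know of no earlier proof that it does for truthful combinatorial auctions
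in the communication model. The table summarizes the two-bidder case.

\begin{center}
\begin{tabular}{lll}
\hline
Two submodular bidders & Previously & This paper\\
\hline
Deterministic truthful, cannot beat & $17/18$ \cite{DV13} &
  $1/\varphi \approx 0.618$\\
Universally truthful, can achieve & $1/\varphi$ \cite{Q26} & $2/3$\\
\hline
\end{tabular}
\end{center}

We do not determine the optimal ratios. For two bidders, the optimal
deterministic ratio remains somewhere between $1/2$ and $1/\varphi$.

\subsection{Related Work}

\paragraph{Communication lower bounds for truthful auctions.}
Dobzinski~\cite{D16} showed that low communication forces a truthful
mechanism to use few menus. Our Lemma~\ref{l:menus} and its probing
valuations are adapted from that work. Using this framework, Assadi,
Khandeparkar, Saxena, and Weinberg~\cite{AKSW20} gave the first separation
between truthful mechanisms and algorithms, a bound of $179/240$ for two
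XOS bidders.

The closest work to ours is by Ron et al.~\cite{RTWZ24}. They prove a bound
of $0.366$ for three bidders who are subadditive or single-minded, and a
bound of $1/\varphi$ for two bidders who are XOS or single-minded.
Theorem~\ref{t:lower} reaches the latter constant within the much smaller
class of submodular valuations. Our final calculation, like theirs, plays a
price that is too high against one that is too low. The communication
bounds in both earlier papers are exponential in $m$, slightly larger than
ours. Hiding information in small perturbations of a concave function goes
back to Nisan and Segal~\cite{NS06}.

\paragraph{Restricted mechanisms.}
Much stronger inapproximability is known for VCG-based
mechanisms~\cite{DSS15,QW24} and for mechanisms limited to value
queries~\cite{D11,DuV11}. For multi-unit auctions, Dobzinski and
Nisan~\cite{DN15} prove a tight bound for scale-invariant mechanisms. There
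are also lower bounds under the stronger requirement that following the
protocol be a dominant strategy~\cite{DRV22,Q26}. None of these covers
general truthful mechanisms.

\paragraph{Randomized mechanisms.}
For many bidders, universally truthful mechanisms lose only a
$\mathrm{poly}(\log\log m)$ factor~\cite{AKS21}. For two submodular
bidders, Qiu~\cite{Q26} recently gave the first such mechanism to beat
$1/2$, with ratio $1/\varphi$. His mechanism also has the dominant-strategy
property, which we do not claim for ours. Without incentives, $13/17$ is
achievable for two bidders~\cite{FV10}.

Our mechanism combines two familiar devices. One is to measure marginal
values against a random sample, as in~\cite{KMVV13}. The other is to bias
an item-by-item comparison at random, as in truthful
scheduling~\cite{NR01}.

\section{The Model}

\subsection{The Bidders and Their Objectives}

\paragraph{Valuations.}
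The set of items is $M=\{1,\ldots,m\}$. A \emph{valuation} is a monotone
submodular function $v$ on subsets of $M$ with $v(\emptyset)=0$. We write
$v(S \mid R) = v(S\cup R)-v(R)$. A bidder's utility is its value for its
bundle minus its payment.

\paragraph{Precision.}
All values lie in the grid $\Gamma = 2^{-2m}\mathbb{Z}$ and are at most
$2^{2m}$, so each takes $O(m)$ bits. A mechanism for a larger domain
restricts to this one, so the lower bound applies to it as well. The
mechanism in Section~\ref{s:upper} works for any precision.

\paragraph{Welfare.}
An \emph{allocation} gives the bidders disjoint bundles, which need not
cover $M$. Its \emph{welfare} is the sum of the bidders' values, and $\OPT$
is the largest possible welfare.

\subsection{Mechanisms and Communication}

\begin{definition}[Mechanism]
A \emph{deterministic mechanism} is a protocol in which the bidders write
bits on a shared blackboard, and whose transcript determines an allocation
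and payments. Its \emph{communication} is the largest number of bits
written. It is a \emph{$\rho$-approximation} if its welfare is at least
$\rho\cdot\OPT$ on every profile of valuations.
\end{definition}

A mechanism with communication $c$ has at most $2^c$ transcripts. With two
bidders, it also has the \emph{rectangle property}: if the profiles $(v,w)$
and $(v',w')$ produce the same transcript, then $(v,w')$ produces it too.

\begin{definition}[Truthfulness]
A deterministic mechanism is \emph{truthful} if, for every profile, no
bidder can increase its utility by following the protocol for a different
valuation. A \emph{universally truthful} mechanism is a distribution over
deterministic truthful mechanisms. Its approximation ratio refers to its
expected welfare.
\end{definition}

\subsection{Menus}

Fix a deterministic truthful mechanism and the valuations of all bidders
but one. For a bundle $X$, let $P^0(X)$ be the smallest payment of the
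remaining bidder over all reports that win it a superset of $X$. If there
is no such report, let $P^0(X)=\infty$.

\begin{definition}[Menu]
The bidder's \emph{menu} is the function $P(X) = P^0(X)-P^0(\emptyset)$.
\end{definition}

A menu is nonnegative and monotone, and $P(\emptyset)=0$. Truthfulness and
the monotonicity of valuations give the \emph{taxation principle}: a bidderwith valuation $v$ receives a bundle $X$ that maximizes $v(X)-P(X)$ over all
$X \sse M$, and pays $P^0(X)$. In particular, a bidder with the zero
valuation pays $P^0(\emptyset)$.

\begin{example}[Grand Bundle]\label{ex:bundle}
A second-price auction for the whole of $M$ is truthful. With two bidders
it is a $1/2$-approximation. It does no better when the bidders have equal
total values and want disjoint sets of items.
\end{example}

\begin{example}[Singleton Prices]\label{ex:singleton}
Two bidders each buy a smallest utility-maximizing bundle, where the price
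of an item is the other bidder's value for that item alone. By
submodularity, a bidder buys an item only if its own singleton value is
strictly larger than its rival's, so the bundles are disjoint. This
mechanism is truthful, and it is optimal when the bidders are additive and
want disjoint sets. It sells nothing when their valuations are identical.
\end{example}

\section{An Impossibility Result for Deterministic Mechanisms}

\subsection{Can One Deterministic Mechanism Do Both?}

Examples~\ref{ex:bundle} and~\ref{ex:singleton} fail for different reasons.
The first uses too few bundles to fit the bidders' interests. The second
uses many bundles, but avoids conflicts by wasting items. The question is:
\begin{quote}
Can a deterministic truthful mechanism with low communication use many
bundles without wasting many items?
\end{quote}

\subsection{No Deterministic Mechanism Beats the Golden Ratio}

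Logarithms are base 2.

\begin{theorem}[Main Impossibility Result]\label{t:lower}
Fix $\eps>0$ and let $k=\lceil 1/\eps\rceil$. For all sufficiently large
$m$ and all $n\ge2$, every deterministic truthful
$(1/\varphi+\eps)$-approximation for $n$ submodular bidders has
communication at least
\[
2^{\,m/(\log m)^{3k+4}}.
\]
\end{theorem}

The deterministic algorithm of Buchbinder and Feldman~\cite{BF24} maximizes
a monotone submodular function under a matroid constraint to within
$1-1/e-\eps$, using polynomially many value queries. Welfare maximization
is a special case, which gives the following.

\begin{corollary}
For every $n\ge2$, polynomial-communication deterministic algorithms
achieve a strictly better ratio for $n$ submodular bidders than
polynomial-communication deterministic truthful mechanisms do.
\end{corollary}

\paragraph{Discussion.}
In the hard instance, Alice values all items about equally. Bob's value is
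split evenly among $k$ small random sets, or \emph{levels}, of rapidly
growing size. To serve both bidders, the mechanism must give Alice a bundle
that avoids Bob's levels.

A bundle that avoids a large level is tailored to Bob's valuation, so each
such bundle is offered to Alice only rarely. Alice's valuation can carry an
independent hidden bit for every rare bundle. These bits, together with the
boost of Section~\ref{ss:idea}, deny Bob all of the smaller levels.
Conversely, a bundle that is offered often cannot avoid the large levels.
The proof finds the level at which one regime gives way to the other, and
applies both arguments there.

\subsection{Two Lemmas}

The first lemma says that Bob's prices are nearly blind to Alice's
valuation. It adapts an argument of Dobzinski~\cite{D16}.

\begin{lemma}[Few Menus]\label{l:menus}
Consider a two-bidder deterministic truthful mechanism with communication
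$c$ and $m \ge 2$ items, and let $\gamma\le1$ be a power of two. Alice's
valuations can be partitioned into at most $2^{4c/\gamma}$ classes with the
following property. If two valuations in one class induce the menus $Q$ and
$Q'$ for Bob, then for every bundle $T$, either both $Q(T)$ and $Q'(T)$
exceed $2$, or both are at most $2$ and $|Q(T)-Q'(T)|<\gamma$.
\end{lemma}

\begin{proof}
For a downward-closed family $\D$ of bundles that contains $\emptyset$,
define the \emph{probe}
\[
w_\D(T) =
\begin{cases}
3\,(2^m-2^{m-|T|}) & \text{if } T\in\D,\\
3\cdot 2^m & \text{otherwise.}
\end{cases}
\]
The marginal value of a new item at $T\in\D$ is $3\cdot2^{m-|T|-1}$ or
$3\cdot 2^{m-|T|}$, and at $T\notin\D$ it is $0$. Marginal values therefore
never increase as $T$ grows, so $w_\D$ is a valuation.

Let $Q_v$ be Bob's menu when Alice has valuation $v$. For each multiple
$\theta$ of $\gamma$ in $[0,2]$, let
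$\D_\theta(v)=\{T : Q_v(T)\le\theta\}$. The \emph{signature} of $v$
consists of the transcript on $(v,0)$ and the transcripts on
$(v,w_{\D_\theta(v)})$ for all such $\theta$. This is $2/\gamma+2\le
4/\gamma$ transcripts, so there are at most $2^{4c/\gamma}$ signatures. It
suffices to show that if $v$ and $v'$ have the same signature, then
$\D_\theta(v)\sse\D_\theta(v')$ for every $\theta$.

Suppose not, and write $\D=\D_\theta(v')$. Some bundle outside $\D$ has
$Q_v$-price at most $\theta$. On the profile $(v,w_\D)$, that bundle gives
Bob value minus price at least $3\cdot2^m-\theta$. Every bundle in $\D$ has
value at most $3\cdot 2^m-3$. Bob therefore receives some $T\notin\D$ with
$Q_v(T)\le\theta$.

By the rectangle property, $(v',w_\D)$ has the same transcript as
$(v,w_\D)$, so Bob gets the same bundle and makes the same payment. His
payments on $(v,0)$ and $(v',0)$ also agree. Hence
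$Q_{v'}(T)=Q_v(T)\le\theta$, which contradicts $T\notin\D$.
\end{proof}

The second lemma is a form of the isolation lemma of Mulmuley, Vazirani,
and Vazirani~\cite{MVV87}. A \emph{noisy copy} of a nonnegative additive
function $\bar w$ is the additive valuation $w$ in which each item value
$w_i$ is independent and uniform in
$\Gamma\cap[\bar w_i,\bar w_i+m^{-2}]$. A function on a family of bundles
is \emph{$\delta$-isolated} if it has a maximizer that beats every other
member of the family by more than $\delta$.

\begin{lemma}[Isolation]\label{l:iso}
Let $f$ be a real-valued function on a nonempty family of bundles, let $w$
be a noisy copy of $\bar w$, and let $\delta\ge2^{-2m}$. For large $m$, the
probability that $w+f$ is not $\delta$-isolated is at most $4m^3\delta$.
\end{lemma}

\begin{proof}
If isolation fails, then two members of the family are within $\delta$ of
the maximum. Let $i$ be an item in exactly one of them. The best value with
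$i$ and the best value without $i$ differ by at most $\delta$. Given the
other item values, this confines $w_i$ to an interval of length $2\delta$.
That interval contains at most $3\delta 2^{2m}$ grid points, while $w_i$ is
uniform over at least $\frac34 m^{-2}2^{2m}$ points. A union bound over $i$
finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t:lower}}

Giving all other bidders the zero valuation reduces the theorem to the case
$n=2$. Asymptotic notation refers to $m\to\infty$ with $\eps$ fixed. For
$0\le\ell\le k$, set
\[
s_\ell=\left\lfloor \frac{m}{(\log m)^{3(k+1-\ell)}}\right\rfloor
\qquad\text{and}\qquad
h_\ell=s_\ell\log^2 m .
\]
Then $s_k=o(m)$, and $h_\ell=o(s_{\ell+1})$ for $\ell<k$. Let $\beta$ be
the largest power of two that is at most $m^{-5}$. Toward a contradiction,
consider a deterministic truthful $(1/\varphi+\eps)$-approximation with
communication $c\le2^{s_0}$.

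\paragraph{Step 1: The valuations.}
Bob's valuation $b$ is random. Choose independent uniformly random sets
$L_1,\ldots,L_k\sse M$ with $|L_\ell|=s_\ell$, and let $b$ be a noisy copy
of
\[
T\;\mapsto\;\frac1k\sum_{\ell=1}^k\frac{|T\cap L_\ell|}{s_\ell}.
\]
We call the sets and the noise together Bob's \emph{type}, and denote it by
$b$ as well. Note that $1\le b(M)\le1+1/m$. Write
$L_{\le\ell}=L_1\cup\cdots\cup L_\ell$, with $L_{\le 0}=\emptyset$.

Alice's \emph{base valuation} is
\[
a(X)=a_0(X)+12\beta\left(m|X|-\binom{|X|}{2}\right),
\]
where $a_0$ is a noisy copy of $X\mapsto\varphi|X|/m$, to be fixed in
Step~2. For large $m$,
\begin{equation}\label{eq:base}
\varphi|X|/m\;\le\; a(X)\;\le\;\varphi|X|/m+2/m .
\end{equation}
The second term of $a$ has marginal value $12\beta(m-|X|)$ at $X$. Adding a
function with values in $\{0,6\beta\}$ changes each marginal value by at
most $6\beta$. So $a$ plus any such function that vanishes at $\emptyset$
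is still a valuation.

\paragraph{Step 2: Alice's best bundle containing each item.}
Let $P_b$ be Alice's menu when Bob has type $b$. Let $X_0(b)$ maximize
$a(X)-P_b(X)$ over all bundles, with value $U_0(b)$. For each item $i$, let
$X_i(b)$ maximize it over the bundles that contain $i$, with value
$U_i(b)$. Break ties by a fixed order. Define the \emph{loss} of item $i$
as
\[
p_i(b)=U_0(b)-U_i(b)\ge0 .
\]

We claim that $p_i(b)\le10$. Suppose that Alice adds $10$ to her value for
every bundle containing $i$. An allocation that does not give her $i$ has
welfare less than $3$, while $\OPT\ge10$. So she receives $i$, and the
taxation principle gives $U_i(b)+10\ge U_0(b)$.

Call $b$ \emph{separated} if all $m+1$ of these maximization problems, over
the bundles of finite price, are $10\beta$-isolated. For each fixed $b$,
Lemma~\ref{l:iso} bounds the probability over $a_0$ that $b$ is not
separated by $40(m+1)m^3\beta=o(1)$. By averaging, we can fix $a_0$ so that
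a random $b$ is separated with probability $1-o(1)$. From now on, $a$ is
fixed.

\paragraph{Step 3: Common and rare bundles.}
For a bundle $X$, let
\[
\pi(X)=\Prob_b\big[X\in\{X_0(b),X_1(b),\ldots,X_m(b)\}\big].
\]
For $0\le\ell<k$, call $X$ \emph{$\ell$-common} if $X=\emptyset$ or
$\pi(X)\ge2^{-h_\ell}$, and \emph{$\ell$-rare} otherwise. By convention,
every bundle is $k$-common. Because $\sum_X\pi(X)\le m+1$, the number of
$\ell$-common bundles is at most $(m+2)2^{h_\ell}$ for $\ell<k$.

Call $b$ \emph{typical} if, for all $0\le\ell<\ell'\le k$ and every
$\ell$-common bundle $X$,
\begin{equation}\label{eq:typical}
\frac{|X\cap L_{\ell'}|}{s_{\ell'}}\;\ge\;\frac{|X|}{m}-\eps .
\end{equation}
For a fixed $X$, Hoeffding's inequality for sampling without
replacement~\cite{H63} shows that~\eqref{eq:typical} fails with probability
at most $\exp(-2\eps^2s_{\ell'})$. The common bundles do not depend on the
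sampled type, and $h_\ell=o(s_{\ell'})$. By a union bound, $b$ is typical
with probability $1-o(1)$. Call $b$ \emph{good} if it is separated and
typical.

The \emph{stage} of $b$ is the least $j\in\{0,\ldots,k\}$ for which some
bundle in
\[
\{X_0(b)\}\cup\{X_i(b): i\in L_{\le j}\}
\]
is $j$-common.

No good type has stage $0$. To see this, suppose that $b$ does, and let
$\sigma=|X_0(b)|/m$. On the profile $(a,b)$, Alice receives $X_0(b)$.
By~\eqref{eq:base} and~\eqref{eq:typical}, the welfare is at most
\[
\varphi\sigma+(1-\sigma+\eps)+o(1)\;\le\;\varphi+\eps+o(1).
\]
Giving $L_{\le k}$ to Bob and the rest to Alice shows that
$\OPT\ge\varphi+1-o(1)=\varphi^2-o(1)$. This contradicts the approximation
guarantee.

\paragraph{Step 4: The boost.}
Let $b$ be a good type with stage $j\ge1$. Choose an item $e$ for which
$X_e(b)$ is $j$-common. Such an item exists by the definition of the stage.
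(If the $j$-common bundle is $X_0(b)$, then it is $0$-rare and so nonempty,
and any of its items will do.) Let $J=L_{\le j-1}\cup\{e\}$.

For $i\in J$, let $q_i$ be $p_i(b)$ rounded down to a multiple of $\beta$,
except that we add a further $3\beta$ to $q_e$. The \emph{boost} is the
unit-demand valuation
\[
u(X)=\max_{i\in X\cap J}q_i ,
\]
with $u(X)=0$ if $X \cap J=\emptyset$.

Many types share one boost. Since $p_i(b)\le 10$, the data
$(j,J,e,(q_i)_{i\in J})$ of a stage-$j$ type can be written in
$O(s_{j-1}\log m)$ bits. Good types have probability $1-o(1)$, so some stage
$j \ge 1$ accounts for probability at least $1/(2k)$. Fix this $j$, and
write $s=s_{j-1}$ and $h=h_{j-1}$. By the pigeonhole principle, there is a
set $\Ev$ of good types with identical data such that
\begin{equation}\label{eq:event}
\Prob[b\in\Ev]\ge2^{-g},
\qquad\text{where $g$ is an integer with } g=\Theta(s\log m).
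\end{equation}
Note that $g=o(h)$. From now on, $J$, $e$, and $u$ are fixed.

Let $\R$ be the family of $(j-1)$-rare bundles. For $z\in\{0,1\}^{\R}$,
extended by $z_X=0$ for $X\notin\R$, define
\[
v_z(X)=a(X)+u(X)+6\beta z_X .
\]
This is a valuation by Step~1. For $b\in\Ev$, call $X_0(b)$ and the bundles
$X_i(b)$ with $i\in J$ the \emph{candidates} of $b$. By the minimality of
the stage, every candidate other than $X_e(b)$ lies in $\R$. Let $\R(b)$ be
the set of candidates that lie in $\R$. Then $|\R(b)|\le r$, where
$r=ks+2$.

\medskip\noindent
\textbf{Claim.} \emph{Let $b\in\Ev$. If $z$ vanishes on $\R(b)$, then Alice
receives $X_e(b)$ on the profile $(v_z,b)$. If $X\ne X_e(b)$ is a candidate
and $z$ equals $1$ on $X$ and $0$ on the rest of $\R(b)$, then she receives
$X$.}

\medskip
To prove the claim, drop $b$ from the notation, and call
$a(X)+u(X)-P_b(X)-U_0$ the \emph{score} of $X$. By construction,
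$U_i+q_i-U_0$ lies in $(-\beta,0]$ for $i\in J\sm\{e\}$, and in
$(2\beta,3\beta]$ for $i=e$. So every candidate has score greater than
$-\beta$, and $X_e$ has score greater than $2\beta$.

For upper bounds, consider a bundle $X$ that meets $J$, and pick
$i\in X\cap J$ with $u(X)=q_i$. The score of $X$ is at most $U_i+q_i-U_0$.
Because $b$ is separated, it is smaller than this by more than $10\beta$
unless $X=X_i$. Similarly, a bundle that misses $J$ has score at most $0$,
and less than $-10\beta$ unless it is $X_0$. Therefore:
\begin{itemize}
\item $X_e$ has score in $(2\beta,3\beta]$;
\item every other candidate has score in $(-\beta,0]$;
\item every non-candidate has score less than $-7\beta$.
\end{itemize}
Alice's bundle maximizes the score plus $6\beta z_X$, and the claim
follows.

\paragraph{Step 5: Bob's prices cannot follow.}
Apply Lemma~\ref{l:menus} with $\gamma=2^{-2g}$. Some class contains $v_z$
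for all $z$ in a set $Z\sse\{0,1\}^\R$ with
\begin{equation}\label{eq:Z}
|Z|\;\ge\;2^{-4c/\gamma}\cdot2^{|\R|}.
\end{equation}
Let $Q_z$ be the menu that $v_z$ induces for Bob, and let $Q$ be one of the
menus $Q_z$ with $z\in Z$.

The menu $Q$ does not depend on the sampled type, and $\gamma\ge2^{-2m}$.
By Lemma~\ref{l:iso}, $b-Q$ fails to be $2\gamma$-isolated on the bundles
of finite price with probability at most $8m^3\gamma\le2^{-g-1}$. Let
$\Ev'$ be the set of types in $\Ev$ for which isolation holds.
By~\eqref{eq:event}, $\Prob[b\in\Ev']\ge2^{-g-1}$.

For $b\in\Ev'$, let $T(b)$ be the maximizer of $b-Q$. Bob receives $T(b)$
on the profile $(v_z,b)$ for \emph{every} $z\in Z$. Indeed, let $T'$ be the
bundle he receives. Since $b(M)\le2$, an optimal bundle never costs more
than $2$. By Lemma~\ref{l:menus}, the menus $Q$ and $Q_z$ then differ by
less than $\gamma$ on both $T'$ and $T(b)$. So $T'$ is within $2\gamma$ of
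optimal for $b-Q$, and isolation gives $T'=T(b)$.

Next, we choose $N=\lfloor2^{h-g-2}/r\rfloor$ types in $\Ev'$ whose sets
$\R(b)$ are pairwise disjoint. This can be done greedily. The types chosen
so far use at most $Nr$ bundles, each with $\pi(X)<2^{-h}$. They rule out a
set of types of probability at most $Nr2^{-h}\le2^{-g-2}$, which is less
than the probability of $\Ev'$.

Suppose that, for each of these $N$ types, some $0/1$ pattern on $\R(b)$
appears in no $z\in Z$. By disjointness,
\[
|Z|\;\le\;(1-2^{-r})^N\,2^{|\R|}\;\le\;2^{-N2^{-r}}\,2^{|\R|}.
\]
Comparing with~\eqref{eq:Z} gives
\[
c\;\ge\;\tfrac14\gamma N2^{-r}\;=\;2^{h-O(g)}\;>\;2^{s_0},
\]
contrary to our assumption. So there is a type $b\in\Ev'$ for which every
pattern on $\R(b)$ appears in $Z$. Fix this $b$.

By the Claim, each candidate of $b$ is Alice's bundle on $(v_z,b)$ for some
$z\in Z$. Bob receives $T(b)$ on all of these profiles. By feasibility,
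$T(b)$ is disjoint from every candidate.

\paragraph{Step 6: Counting the welfare.}
Let $\sigma=|X_e(b)|/m$. We bound Bob's value level by level.
\begin{itemize}
\item Every item $i\in L_{\le j-1}$ lies in the candidate $X_i(b)$, so the
  levels below $j$ contribute nothing.
\item Level $j$ contributes at most $1/k\le\eps$.
\item The candidate $X_e(b)$ is $j$-common. By~\eqref{eq:typical}, $T(b)$
  contains at most a $1-\sigma+\eps$ fraction of each level above $j$.
\end{itemize}
Including the noise,
\begin{equation}\label{eq:bob}
b(T(b))\;\le\;1-\sigma+2\eps+o(1).
\end{equation}

Now consider two profiles $(v_z,b)$ with $z\in Z$: one on which Alice
receives $X_0(b)$, and one on which she receives $X_e(b)$. Let $W_0$ and
$W_e$ be their welfares. Every item of $X_0(b)$ has loss $0$, so
$u(X_0(b))\le3\beta$. Every item of $X_e(b)$ has loss at most $p_e(b)$, so
$u(X_e(b))=q_e$. By~\eqref{eq:base} and~\eqref{eq:bob},
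\begin{align*}
W_0&\le\varphi+(1-\sigma)+2\eps+o(1),\\
W_e&\le\varphi\sigma+q_e+(1-\sigma)+2\eps+o(1).
\end{align*}
Average these with weights $1-1/\varphi$ and $1/\varphi$. The terms in
$\sigma$ cancel, leaving
\[
\min\{W_0,W_e\}\;\le\;\varphi+\frac{q_e}{\varphi}+2\eps+o(1).
\]

On both profiles, we could give Bob $L_{\le k}\sm\{e\}$ and give Alice
everything else. Since $|L_{\le k}|=o(m)$ and $b(\{e\})=o(1)$,
\[
\OPT\;\ge\;\varphi+q_e+1-o(1)\;=\;\varphi^2+q_e-o(1).
\]
So one of the two profiles has welfare at most
$\OPT/\varphi+2\eps+o(1)$. For large $m$ we have $\OPT>2.5$, and this
welfare is less than $(1/\varphi+\eps)\OPT$. This contradiction shows that
$c>2^{s_0}\ge2^{m/(\log m)^{3k+4}}$. \qed

\begin{remark}[Variations of Theorem~\ref{t:lower}]
\leavevmode
\begin{itemize}
\item[(a)] The bound applies to every valuation class that contains the
  submodular valuations. For XOS bidders, it lowers the deterministic
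  threshold of $179/240$ in~\cite{AKSW20} to $1/\varphi$.
\item[(b)] Communication enters the proof only through
  Lemma~\ref{l:menus}. So a deterministic truthful
  $(1/\varphi+\eps)$-approximation, however it is implemented, must offer
  Bob more than $2^{2^{s_0}}$ different menus.
\end{itemize}
\end{remark}

\section{The Welfare Achieved by Randomized Mechanisms}\label{s:upper}

The instance in Theorem~\ref{t:lower} is built around the exact prices of
one deterministic mechanism. This section shows that a mechanism that
randomizes its prices can do strictly better.

We modify Example~\ref{ex:singleton} in two ways. Each bidder first
receives a free random bundle, and prices are marginal values given that
bundle. The prices are also tilted at random toward one bidder.

\begin{definition}[Sample-and-Tilt Mechanism]\label{d:mech}
Let Alice and Bob have valuations $v_A$ and $v_B$.
\begin{enumerate}
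\item Draw $p\in[0,1/2]$ with density $\frac23(1-p)^{-3}$. Independently
  place each item in $R_A$ with probability $p$, in $R_B$ with probability
  $p$, and in $C$ otherwise.
\item Independently draw $t$ uniformly from $(0,1]$. Set $\lambda=t$ or
  $\lambda=1/t$, each with probability $1/2$.
\item For each $i\in C$, Alice reports $a_i=v_A(\{i\}\mid R_A)$ and Bob
  reports $b_i=v_B(\{i\}\mid R_B)$.
\item Alice picks a smallest set $S\sse C$ that maximizes
  $v_A(S\mid R_A)-\lambda\sum_{i\in S}b_i$. She receives $R_A\cup S$ and
  pays $\lambda\sum_{i\in S}b_i$.
\item Bob picks a smallest set $T\sse C$ that maximizes
  $v_B(T\mid R_B)-\lambda^{-1}\sum_{i\in T}a_i$. He receives $R_B\cup T$
  and pays $\lambda^{-1}\sum_{i\in T}a_i$.
\end{enumerate}
\end{definition}

\begin{theorem}[A Universally Truthful $2/3$-Approximation]\label{t:upper}
For two submodular bidders, the sample-and-tilt mechanism is feasible and
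universally truthful, and its expected welfare is at least
$\frac23\OPT$. It uses $O(m)$ value queries and two demand queries, and
hence polynomial communication.
\end{theorem}

\begin{corollary}
For two submodular bidders and polynomial communication, universally
truthful mechanisms achieve a strictly better ratio than deterministic
truthful mechanisms do.
\end{corollary}

\paragraph{Discussion.}
The two sources of welfare cover for each other. If the valuations have
sharply diminishing returns, then the free bundles are already valuable. If
they are close to additive, then marginal values make accurate prices. The
tilt halves the damage that these prices do, and the density of $p$ is
chosen so that the shape of the valuations drops out of the final bound.

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Because $S$ is a smallest optimal set, every $i\in S$ has marginal value
strictly above its price. By submodularity, $a_i>\lambda b_i$. In the same
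way, $b_i>a_i/\lambda$ for every $i\in T$. So $S$ and $T$ are disjoint.

For fixed random choices, each bidder receives a favorite bundle from a
price list that does not depend on its own valuation. The mechanism is
therefore universally truthful. Step~3 consists of value queries. Each of
Steps~4 and~5 is one demand query, with price $0$ on the bidder's free
bundle and a prohibitive price on the other bidder's.

We bound the welfare by averaging over $\lambda$, then over the partition,
and then over $p$. Let $(O_A,O_B)$ be an optimal allocation.

\emph{Averaging over $\lambda$.}
Fix the partition. Write $b(S)=\sum_{i\in S}b_i$, and let
\[
U(\lambda)=\max_{S\sse C}\big[v_A(S\mid R_A)-\lambda b(S)\big].
\]
This function is bounded, convex, and piecewise linear. Away from finitely
many values of $\lambda$, Alice's purchase satisfies $b(S)=-U'(\lambda)$.
Its value is then $V(\lambda)=U(\lambda)-\lambda U'(\lambda)$. Integration
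by parts gives
\[
\int_0^1V(t)\,dt=2\int_0^1U(t)\,dt-U(1).
\]
Since $V(1/t)$ is the derivative of $t\,U(1/t)$, we also have
$\int_0^1V(1/t)\,dt=U(1)$. Averaging these two identities, and using
$O_A\cap C$ as a feasible purchase,
\begin{equation}\label{eq:tilt}
\E_\lambda[V(\lambda)]=\int_0^1U(t)\,dt
\;\ge\; v_A(O_A\cap C\mid R_A)-\tfrac12\,b(O_A\cap C).
\end{equation}
The symmetric bound holds for Bob, because $1/\lambda$ has the same
distribution as $\lambda$.

\emph{Averaging over the partition.}
Fix $p$, and let $\kappa=(1-2p)/(1-p)$. Define
\[
F_A(p)=\E[v_A(R_A)]
\qquad\text{and}\qquad
\Delta_A=\E[v_A(O_A\mid R_A)],
\]
and define $F_B$ and $\Delta_B$ in the same way. Let $G=F_A+F_B$, which is
a polynomial in $p$ with $G(0)=0$. By monotonicity,
$\Delta_A+\Delta_B\ge\OPT-G(p)$.

Given $R_A$, each item outside $R_A$ lies in $C$ with probability $\kappa$.
Adding the items of $O_A$ one at a time and using submodularity shows that
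\begin{equation}\label{eq:value}
\E[v_A(O_A\cap C\mid R_A)]\;\ge\;\kappa\Delta_A .
\end{equation}

To bound the prices, differentiate $F_B$ to get
\[
\sum_{i\in M}\E[v_B(\{i\}\mid R_B)]=(1-p)F_B'(p).
\]
By submodularity, the terms with $i\in O_B$ add up to at least $\Delta_B$.
The sets $O_A$ and $O_B$ are disjoint, and given $R_B$, each item outside
$R_B$ lies in $C$ with probability $\kappa$. Hence
\begin{equation}\label{eq:price}
\E[b(O_A\cap C)]=\kappa\sum_{i\in O_A}\E[v_B(\{i\}\mid R_B)]
\;\le\;\kappa\big((1-p)F_B'(p)-\Delta_B\big).
\end{equation}

Let $W(p)$ be the expected welfare given $p$. The free bundles contribute
$G(p)$. Combining~\eqref{eq:tilt}--\eqref{eq:price} with their counterparts
for Bob gives
\begin{align}
W(p)&\;\ge\; G(p)+\tfrac32\kappa(\Delta_A+\Delta_B)-\tfrac12(1-2p)G'(p)
\notag\\
&\;\ge\;\tfrac32\kappa\,\OPT+\big(1-\tfrac32\kappa\big)G(p)
-\tfrac12(1-2p)G'(p).\label{eq:W}
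\end{align}

\emph{Averaging over $p$.}
Let $\omega(p)=(1-p)^{-3}$. The derivative of $(1-2p)\omega(p)$ is
$(3\kappa-2)\omega(p)$. After multiplication by $\omega(p)$, the last two
terms of~\eqref{eq:W} are therefore the derivative of
\[
-\tfrac12(1-2p)\,\omega(p)\,G(p).
\]
This expression vanishes at $p=0$ and at $p=1/2$, so those terms integrate
to zero. Finally,
\[
\int_0^{1/2}\kappa\,\omega(p)\,dp
=\int_0^{1/2}\big(2(1-p)^{-3}-(1-p)^{-4}\big)\,dp
=3-\tfrac73=\tfrac23 .
\]
The density of $p$ is $\frac23\omega$, so the expected welfare is at least
$\frac23\cdot\frac32\cdot\frac23\,\OPT=\frac23\,\OPT$.
\end{proof}

\begin{remark}[Tightness of the Analysis]
Suppose that the bidders are additive and want disjoint sets of items. Then
an item is lost exactly when it is given for free to the wrong bidder, so
$W(p)=(1-p)\OPT$. Since $\E[p]=1/3$, the mechanism's ratio is exactly
$2/3$.
\end{remark}

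\section{Future Directions}

Truthfulness and determinism each carry a cost in submodular auctions. How
large are these costs? We highlight two cases.

\paragraph{The optimal deterministic ratio.}
Our proof stops at $1/\varphi$ because of the one candidate that may be a
common bundle. Alice may be able to obtain the item $e$ only by switching
to a bundle that leaves Bob a constant fraction of his large levels. Hidden
bits cannot choose among several common bundles, so we cannot use them to
take away the rest. A stronger argument might lower the bound to $1/2$.
Alternatively, menus of this kind might lead to a deterministic mechanism
that beats the grand-bundle auction.

\paragraph{The optimal randomized ratio.}
For two bidders, Theorem~\ref{t:upper} leaves a gap between $2/3$ and the
ratio of $13/17$ known without incentives. Our lower bound says nothing
here, because a boost calibrated to one menu does not create ties in
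another. It would also be interesting to know how far the sample-and-tilt
approach extends to more bidders.

\end{document}
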